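\documentclass[12pt,a4paper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\mB{\mathcal{B}}
\def\mH{\mathcal{H}}
\def\mJ{\mathcal{J}}
\def\mL{\mathcal{L}}
\def\mP{\mathcal{P}}
\def\mU{\mathcal{U}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fk{\mathfrak{k}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fG{\mathfrak{G}}
\def\fK{\mathfrak{K}}
\def\fP{\mathfrak{P}}
\def\fQ{\mathfrak{Q}}
\def\bK{\mathbf{K}}
\def\GL{\mathrm{GL}}
\def\Mp{\mathrm{Mp}}
\def\Or{\mathrm{O}}
\def\Sp{\mathrm{Sp}}
\def\Un{\mathrm{U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
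\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{First Occurrence in the Real Theta Correspondence and the Non-vanishing of Global Theta Lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine when the theta lift of an arbitrary irreducible representation of a real metaplectic, symplectic, orthogonal or unitary group is non-zero. In every Witt tower, the first occurrence is given by differences of minimal degrees of $K$-types. We also prove that, in the second term range, the normalized doubling zeta integral detects the non-vanishing of real theta lifts. This removes the restriction on real places from the theorems of Gan--Qiu--Takeda and Yamana, so that the local-global criterion for the non-vanishing of theta lifts of cusp forms holds over every number field.
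\end{abstract}

{\scriptsize
\begin{tabular}{ll}
\textbf{MSC (2020)} & Primary 11F27; Secondary 22E46, 11F70\\
\textbf{Keywords} & metaplectic group, theta correspondence, first occurrence, doubling method
\end{tabular}}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection*{Overview}

Let $W$ be a symplectic space and $V$ a quadratic space over a local field of characteristic zero, and put $\alpha=\dim V-\dim W-1$. An irreducible representation $\pi$ of $\Mp(W)$ has a theta lift $\theta_V(\pi)$ to $\Or(V)$, which is irreducible or zero.

Adams \cite{Ada89} predicted the Arthur parameter of $\theta_V(\pi)$, on the assumption that $\theta_V(\pi)\neq0$. Arthur packets for $\Mp(W)$ were defined by W.-W. Li \cite{Li24}. Over $p$-adic fields, J. Chen \cite{Che26} constructed them and verified the prediction for $\alpha\gg0$. To apply results of this kind, locally or globally, one has to know when the lift is non-zero. This article is about that question.

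For $p$-adic fields it was answered by Atobe--Gan \cite{AG17} and Baki\'c--Hanzer \cite{BH21}, and for $\CC$ by Adams--Barbasch \cite{AB95}. Over $\RR$ there are infinitely many Witt towers with a given discriminant. The conservation relation \cite{SZ15} gives an equality for one pair of them and inequalities for the rest, and a lift can vanish for arbitrarily large $\alpha$. The answer is known for compact pairs \cite{KV78}, in the stable range \cite{Li89}, for groups of almost equal rank \cite{Moe89,AB98,Pau98,Pau05}, for sufficiently regular discrete series \cite{Li90}, and for tempered representations of unitary groups \cite{Ato20}. Necessary conditions and sufficient conditions in terms of nilpotent orbits are given in \cite{Zhu19}. To our knowledge, no criterion covering all representations was available.

Let $\pi$ be an irreducible admissible representation of $\Mp(2n,\RR)$, genuine or not. Put
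$$d_\pi(h)=\min_\sigma\sum_{j=1}^n|\sigma_j-h|,$$
where $\sigma=(\sigma_1,\dots,\sigma_n)$ runs over the highest weights of the $K$-types of $\pi$. Our main results are as follows.

\begin{theorem}(Theorem \ref{thm: first occurrence})\label{intro: 1}
Let $V$ have signature $(p,q)$, put $h=\frac{p-q}{2}$, and suppose that the weights of $\pi$ lie in $(h+\ZZ)^n$. Then $\theta_V(\pi)\neq0$ if and only if
$$p\ge n+\frac{d_\pi(h)-d_\pi(h+2)}{2}\qquad\text{and}\qquad q\ge n+\frac{d_\pi(h)-d_\pi(h-2)}{2}.$$
\end{theorem}

No unitarity, regularity or rank hypothesis is made. We treat unitary groups at the same time, and we obtain a similar formula for lifts from $\Or(p,q)$ (Theorem \ref{thm: orthogonal}).

Real places are also the obstacle in the global theory. The Rallis inner product formula, completed by Gan--Qiu--Takeda \cite{GQT14} and Yamana \cite{Yam14}, expresses the norm of a theta lift through an $L$-value and normalized local zeta integrals $Z_v^*$. The latter are restricted to a submodule $R(V_v)$ of a degenerate principal series. When $\alpha>0$ and $v$ is real, it was left open in \cite[\S 11]{GQT14} whether this restriction is non-zero whenever the local lift is. For this reason the general non-vanishing theorem there yields a non-zero lift only after a possible change of the signatures of $V$. We settle the local question.

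\begin{theorem}(Theorem \ref{thm: zeta})\label{intro: 2}
Let $V$ be a real quadratic or complex Hermitian space with $\alpha\ge0$. Then $\theta_V(\pi)\neq0$ if and only if $Z^*$ is non-zero on $R(V)$.
\end{theorem}

\begin{theorem}(Theorem \ref{thm: global})\label{intro: 3}
Let $\pi$ be an irreducible cuspidal representation of a metaplectic, symplectic or unitary group over a number field. Suppose that $\alpha>0$ and that the lifts of $\pi$ to the smaller members of the Witt tower of $V$ vanish. Then the global lift of $\pi$ for $V$ is non-zero if and only if all local lifts are non-zero and $L(\frac{\alpha+1}{2},\pi\times\chi_V)\neq0$.
\end{theorem}

Here $\alpha=\dim V-\dim W$ for unitary groups. As an application, a cusp form on $\Mp(W)$ with Arthur parameter $\boxplus_i\tau_i\boxtimes r(b_i)$ satisfies a Hasse principle for theta lifts as soon as $\alpha\ge\max_ib_i$ (Corollary \ref{coro: hasse}).

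Theorem \ref{intro: 1} also leads to closed formulas. For $\alpha\gg0$, non-vanishing depends only on the associated variety of $\pi$ (Theorem \ref{thm: large alpha}). For tempered representations, the problem reduces to the following statement.

\begin{theorem}(Theorem \ref{thm: discrete})
Let $\pi$ be a discrete series or limit of discrete series of $\Mp(2n,\RR)$, with parameter $(\epsilon_1\lambda_1,\dots,\epsilon_n\lambda_n)$, where $\lambda_1\ge\dots\ge\lambda_n\ge0$ lie in $\frac{p+q}{2}+\ZZ$ and the signs $\epsilon_j$ specify the chamber. Suppose that $\alpha\ge0$, and let $k$ be the number of $\lambda_j>\frac{\alpha}{2}$. Then $\theta_V(\pi)\neq0$ if and only if
$$n-q\le\epsilon_1+\dots+\epsilon_j\le p-n\qquad\text{for all }k\le j\le n.$$
\end{theorem}

We do not compute the Langlands parameter of $\theta_V(\pi)$, and we do not treat quaternionic pairs. For a general Langlands quotient, $d_\pi(h)$ is determined by finitely many $K$-multiplicities, but we give no closed formula for it. Only Corollary \ref{coro: hasse} depends on Arthur's classification.

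\subsection*{Idea of the proofs}

The argument has four steps.

\begin{enumerate}
\item[(1)] Howe \cite{How89} showed that the $K$-types of minimal degree in $\pi$ occur in the joint harmonics. We refine this to an inequality valid for every $K$-type of $\pi$. It compares the degrees attached to two neighbouring towers, and gives the necessity in Theorem \ref{intro: 1}.
\item[(2)] Suppose that $Z^*$ vanishes on $R(V)$. Then it survives on a subquotient generated by a one-dimensional $K$-type, and the generator is killed by the $(i+1)\times(i+1)$ minors of the raising operators (or of the lowering operators) for a specific $i$. We call such a subquotient an obstruction. It behaves like a theta lift to a space of signature $(i,N)$, although $N$ may be negative.
\item[(3)] An obstruction is a quotient of the tensor product of a Weil representation for a definite space and a generalized Verma module. Hence the tensor product argument used for the conservation relation in \cite{KR05,SZ15} applies to it. This gives Theorems \ref{intro: 2} and \ref{intro: 3}.
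\item[(4)] The inequality of step (1) can be read off from associated graded modules, and these do not depend on $N$. So it holds for obstructions too, where it bounds the same difference of degrees from the other side. This gives the sufficiency in Theorem \ref{intro: 1}. Graded Fock models were used earlier to study theta lifts, for instance in \cite{LM15}.
\end{enumerate}

\subsection*{Organization}

The known results that we need are stated in \S\ref{sec: prelim}. Step (1) is carried out in \S\ref{sec: inequality}, and steps (2) and (3) in \S\ref{sec: obstructions}. The first occurrence formula is proved in \S\ref{sec: first occurrence} and made explicit in \S\ref{sec: consequences}. Global lifts are treated in \S\ref{sec: global}. The invariant theory behind step (4) is postponed to \S\ref{sec: proof}.

\section{Notations and preliminaries}\label{sec: prelim}

Except in \S\ref{sec: global}, the base field is $\RR$. Lie algebras are complexified, and representations are $(\fg,K)$-modules.

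\subsection{Dual pairs}

We consider two cases together.
\begin{enumerate}
\item[(S)] $W$ is real symplectic of dimension $w=2n$, $V$ is real quadratic, and $\kappa=2$.
\item[(U)] $W$ is complex skew-Hermitian of dimension $w=n$ and signature $(a,b)$, $V$ is Hermitian, and $\kappa=1$.
\end{enumerate}
Thus $w=\kappa n$. Let $G$ be the metaplectic double cover of $\Sp(W)$ in case (S), and the double cover of $\Un(a,b)$ defined by $\det^{1/2}$ in case (U). Its maximal compact subgroup $K$ covers $\Un(n)$ or $\Un(a)\times\Un(b)$. Write $\fg=\fk\oplus\fp$ and $\fp=\fp^+\oplus\fp^-$.

Weights of $K$ are written as $n$-tuples. In case (U) we \emph{reverse the signs of the last $b$ coordinates}. In both cases the weights of $\fp^\pm$ then have the form $\pm(e_i+e_j)$. The root vectors of $\fp^\pm$ form a symmetric $n\times n$ matrix in case (S) and an $a\times b$ matrix in case (U), so we may speak of the minors of $\fp^\pm$. For $h\in\frac12\ZZ$, let $\chi_h$ be the character of $K$ of weight $(h,\dots,h)$.

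Let $V$ have signature $(p,q)$. Its isometry group has maximal compact subgroup $K_V$ and Lie algebra $\fh=\fk_V\oplus\fp_V$. Put
$$h_V=\frac{p-q}{2},\qquad\alpha=\alpha_V=p+q-w-\kappa+1.$$
Let $\mP_V=\mP_{p,q}$ be the Fock model of the Weil representation, normalized so that $K$ acts on the vacuum by $\chi_{h_V}$. Then $\mP_{V\oplus V'}=\mP_V\otimes\mP_{V'}$. In case (U), introducing splitting characters only twists $\pi$ by a character.

An irreducible representation $\pi$ of $G$ \emph{occurs for} $V$ if it is a quotient of $\mP_V$, that is, if $\theta_V(\pi)\neq0$. By \cite{BS17}, the smooth Weil representation leads to the same notion. The coordinates of the weights of $\pi$ lie in a single class modulo $\ZZ$. We always take $h$ and $h_V$ in this class, since otherwise $\pi$ does not occur.

Changing the signs of the forms on both $W$ and $V$ interchanges $\fp^+$ with $\fp^-$, $p$ with $q$, and $h$ with $-h$. The words ``by symmetry'' refer to this operation.

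\subsection{Degrees}

For a $K$-type with highest weight $\sigma$, put
$$\deg_h\sigma=\sum_j|\sigma_j-h|,\qquad\nu_h^\pm(\sigma)=\sum_j\min\big(\kappa,\max(0,\pm(\sigma_j-h))\big).$$
Then $0\le\nu_h^\pm(\sigma)\le w$, and
\begin{equation}\label{eq: shift}
\deg_{h\pm\kappa}\sigma=\deg_h\sigma+w-2\nu_h^\pm(\sigma).
\end{equation}
The number $\deg_h\sigma$ is the least $e$ such that $\sigma$ occurs in $\chi_h\otimes W_\CC^{\otimes e}$, where $W_\CC=W\otimes_\RR\CC$. Likewise, for a $K_V$-type $\tau$, let $\deg\tau$ be the least $e$ such that $\tau$ occurs in $V_\CC^{\otimes e}$.

\begin{definition}
For a non-zero representation $M$, let $d_M(h)$ be the minimum of $\deg_h$ on the $K$-types of $M$. For irreducible $\pi$, put
$$p_\pi(h)=\frac{w+d_\pi(h)-d_\pi(h+\kappa)}{2},\qquad q_\pi(h)=\frac{w+d_\pi(h)-d_\pi(h-\kappa)}{2}.$$
\end{definition}

These numbers lie in $[0,w]$ by (\ref{eq: shift}). They are integers, because $\deg_h$ has constant parity on the $K$-types of $\pi$. By definition,
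\begin{equation}\label{eq: complementary}
p_\pi(h-\kappa)+q_\pi(h)=w.
\end{equation}

\subsection{The Fock model}

We recall some facts from \cite{KV78} and \cite[\S 3]{How89}. In case (U), $\mP_V$ is the polynomial ring in the entries of matrices $x,y,x',y'$ of sizes $a\times p$, $a\times q$, $b\times p$, $b\times q$. In case (S) the same holds with $a=b=n$, $x'=x$ and $y'=y$. We let $K_V$ act by linear substitutions, which changes its action by at most a character. Write $h=h_V$.

An element of $\fp$ or $\fp_V$ acts as multiplication by a quadratic polynomial, called its \emph{symbol}, plus an operator that lowers the degree. The symbols of $\fp^+$ and $\fp^-$ are the entries of $x\,{}^tx'$ and $y\,{}^ty'$, and they generate the $K_V$-invariants. The symbols of $\fp_V$ are the entries of ${}^txy$ and ${}^tx'y'$. A dot will denote multiplication by symbols.

Let $\mH$ and $\mH'$ be the spaces of $K$-harmonic and $K_V$-harmonic polynomials. They are graded and stable under $K\times K_V$, and
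\begin{equation}\label{eq: harmonics}
\mP_V=\mH\oplus\fp_V\cdot\mP_V=\mH'\oplus\fp\cdot\mP_V.
\end{equation}
Induction on the degree gives
\begin{equation}\label{eq: generation}
\mP_V=\mU(\fh)\mH=\mU(\fg)\mH'.
\end{equation}
The isotypic components have the following description, in which $S_\xi$ is a Schur functor.

\begin{enumerate}
\item[(H1)] $\mH_\sigma$ is homogeneous of degree $\deg_h\sigma$. In case (S), let $\xi$ and $\eta$ be the partitions formed by the positive numbers among the $\sigma_j-h$ and among the $h-\sigma_j$. Then $\mH_\sigma$ is a multiple of the $K_V$-module $S_\xi(\CC^p)\otimes S_\eta(\CC^q)^*$. In case (U), the two blocks of coordinates give pairs $(\xi,\eta)$ and $(\xi',\eta')$, and $\mH_\sigma$ is a multiple of $S_\xi(\CC^p)\otimes S_{\xi'}(\CC^p)^*\otimes S_\eta(\CC^q)^*\otimes S_{\eta'}(\CC^q)$.
\item[(H2)] $\mH'_\tau$ is homogeneous of degree $\deg\tau$. In case (S), let $\tau$ be labelled by the Young diagrams $\xi$ for $\Or(p)$ and $\eta$ for $\Or(q)$. Then $\deg\tau=|\xi|+|\eta|$, and $\mH'_\tau$ is a multiple of the $K$-module $\chi_h\otimes S_\xi(\CC^n)\otimes S_\eta(\CC^n)^*$.
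\end{enumerate}

\subsection{The doubling method}

We apply the notation above to $W\oplus W^-$, writing $\mathbf{G}$, $\bK$ and $\fG=\fK\oplus\fP^+\oplus\fP^-$. The matrices attached to $\fP^\pm$ have size $w\times w$. There is a natural map $G\times G\to\mathbf{G}$. It preserves the coordinates of weights on the first factor and reverses their signs on the second. The Fock model for $\mathbf{G}$ restricts to
$$\mP^\square_{p,q}=\mP_{p,q}\boxtimes\mP_{q,p}.$$

Let $I_V$ be the Siegel degenerate principal series of $\mathbf{G}$ at $s=\frac{\alpha}{2}$ that receives the Siegel--Weil sections for $V$. Let $R(V)=R(p,q)\subset I_V$ be the image of $\mP_V^\square$. The module $I_V$ depends only on $\dim V$ and on $h=h_V$ modulo $\kappa$. We use three facts. The first two are in \cite{KR90,LZ97,LZ98}, and the third is in \cite[\S 5]{Yam14}.

\begin{enumerate}
\item[(D1)] $I_V$ is multiplicity free under $\bK$. Its types are indexed by the sequences $\mu_1\ge\dots\ge\mu_w$ in $h+\kappa\ZZ$. The highest weight is $\mu$ in case (S) and $(\mu,\mu)$ in case (U). We write $\Phi_{h'}$ for a vector spanning the type $(h',\dots,h')$.
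\item[(D2)] $R(V)$ is generated by $\Phi_h$. Its types are those $\mu$ with at most $p$ entries greater than $h$ and at most $q$ entries less than $h$.
\item[(D3)] If $\alpha\ge0$, the doubling zeta integral divided by the standard $L$-factor defines a non-zero element $Z^*\in\Hom_{G\times G}(I_V,\pi\boxtimes\pi^\vee)$.
\end{enumerate}

If an element of $\Hom_{G\times G}(I_V,\pi\boxtimes\pi^\vee)$ is non-zero on $R(V)$, then $\pi$ clearly occurs for $V$.

\subsection{Conservation relations}

The spaces $V$ with $h_V=h$ form a Witt tower. Let $m_\pi(h)$ be the least dimension in this tower for which $\pi$ occurs. It is finite, and $\pi$ occurs for every larger member. Sun and Zhu \cite[\S 7]{SZ15} proved the following for each class modulo $\kappa$.

\begin{enumerate}
\item[(C1)] $m_\pi(h)+m_\pi(h')\ge2w+2|h-h'|$ for distinct $h,h'$ in the class.
\item[(C2)] $m_\pi(h_1)+m_\pi(h_1+\kappa)=2w+2\kappa$ for some $h_1$ in the class.
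\end{enumerate}

For an irreducible representation $\pi'$ of $\Or(p,q)$, let $n(\pi')$ be the least $n$ such that $\pi'$ has a non-zero lift to $\Mp(2n,\RR)$. They also proved:

\begin{enumerate}
\item[(C3)] $n(\pi')+n(\pi'\otimes\det)=p+q$.
\end{enumerate}

\section{An inequality for degrees}\label{sec: inequality}

In this section we prove the necessity of our conditions. We fix $V$ and write $h=h_V$. The source of the inequality is the isomorphism of $\GL(N)$-modules
\begin{equation}\label{eq: star}
\Lambda^c\CC^N\otimes(\Lambda^{c'}\CC^N)^*\cong(\Lambda^{N-c}\CC^N)^*\otimes\Lambda^{N-c'}\CC^N.
\end{equation}

\begin{lemma}\label{lemma: star}
If the $K_V$-type $\tau$ occurs in $\mH_\sigma$, then
$$\deg\tau\le\deg_h\sigma+2\min\big(p-\nu_h^+(\sigma),\,q-\nu_h^-(\sigma)\big).$$
\end{lemma}

\begin{proof}
We use (H1). In case (S), let $c,c'$ be the lengths of the first two columns of $\xi$. In case (U), let them be the lengths of the first columns of $\xi$ and $\xi'$. In both cases $c+c'=\nu_h^+(\sigma)$.

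A Schur module embeds in the tensor product of the exterior powers given by its columns, and $\CC^p$ is self-dual under $\Or(p)$. Hence $\tau$ occurs in
$$\Lambda^c\CC^p\otimes(\Lambda^{c'}\CC^p)^*\otimes V_\CC^{\otimes(\deg_h\sigma-c-c')}.$$
By (\ref{eq: star}), it occurs in $V_\CC^{\otimes e}$ with $e=\deg_h\sigma+2(p-c-c')$. The other bound follows by symmetry.
\end{proof}

\begin{proposition}\label{prop: inequality}
Let $M$ be a non-zero $(\fg,K)$-quotient of $\mP_V$, not necessarily admissible. Then every $K$-type $\sigma$ of $M$ satisfies
$$d_M(h)\le\deg_h\sigma+2\min\big(p-\nu_h^+(\sigma),\,q-\nu_h^-(\sigma)\big).$$
\end{proposition}

\begin{proof}
Let $Q$ be the quotient of $\mP_V$ by the intersection of the kernels of all $(\fg,K)$-maps to $M$. It has the same $K$-types as $M$, and it inherits the actions of $\fh$ and $K_V$.

By (\ref{eq: generation}), the image of $\mH_\sigma$ in $Q$ is non-zero. Choose a $K_V$-type $\tau$ in this image. By (\ref{eq: generation}) again, the image of $\mH'_\tau$ is non-zero. By (H2), $M$ therefore has a $K$-type that occurs in polynomials of degree $\deg\tau$. Thus $d_M(h)\le\deg\tau$, and Lemma \ref{lemma: star} applies.
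\end{proof}

\begin{corollary}\label{coro: necessity}
If $\pi$ occurs for $V$, then $p\ge p_\pi(h)$ and $q\ge q_\pi(h)$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop: inequality} to a $K$-type that minimizes $\deg_{h+\kappa}$. By (\ref{eq: shift}), we get $d_\pi(h)\le d_\pi(h+\kappa)-w+2p$. This is the first inequality, and the second follows by symmetry.
\end{proof}

For orthogonal groups, the same argument already determines the first occurrence. Let $d(\pi')$ be the least degree of an $\Or(p)\times\Or(q)$-type of $\pi'$.

\begin{theorem}\label{thm: orthogonal}
For every irreducible representation $\pi'$ of $\Or(p,q)$, we have
$$n(\pi')=\frac{p+q+d(\pi')-d(\pi'\otimes\det)}{2}.$$
\end{theorem}

\begin{proof}
Take $n=n(\pi')$, and let $Q$ be the maximal $\pi'$-isotypic quotient of $\mP_V$. Let $\tau$ be a $K_V$-type of $\pi'$, and let $c,c'$ be the lengths of the first columns of its two diagrams. Twisting by $\det$ replaces them by $p-c$ and $q-c'$, so
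$$\deg(\tau\otimes\det)=\deg\tau+p+q-2(c+c').$$
Choose a $K$-type $\sigma$ in the image of $\mH'_\tau$ in $Q$. By (H2) and (\ref{eq: star}), we have $\deg_h\sigma\le\deg\tau+2(n-c-c')$. The image of $\mH_\sigma$ is also non-zero, so $d(\pi')\le\deg_h\sigma$. Minimizing over $\tau$ gives
$$d(\pi')\le d(\pi'\otimes\det)-(p+q)+2n(\pi').$$
Add the same inequality for $\pi'\otimes\det$. By (C3) the sum is an equality, so both are equalities.
\end{proof}

\section{Obstructions and zeta integrals}\label{sec: obstructions}

In this section we examine what happens when the zeta integral vanishes on $R(V)$.

\subsection{Obstructions}

\begin{definition}
Let $i\in\ZZ_{\ge0}$. An \emph{upper obstruction} for $\pi$ of rank $i$ and weight $h'$ is a subquotient $X$ of some $I_V$ such that:
\begin{enumerate}
\item[(1)] $X$ is generated by a vector $\Phi$ of type $(h',\dots,h')$;
\item[(2)] $\Phi$ is killed by all $(i+1)\times(i+1)$ minors of $\fP^+$;
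\item[(3)] $\Hom_{G\times G}(X,\pi\boxtimes\pi^\vee)\neq0$.
\end{enumerate}
A \emph{lower obstruction} is defined in the same way, with $\fP^-$ in place of $\fP^+$.
\end{definition}

We need two properties of obstructions. We state them for upper obstructions, and the lower versions follow by symmetry. The first is the analogue of Corollary \ref{coro: necessity}. It will be proved in \S\ref{sec: proof}, using only \S\ref{sec: prelim} and Lemma \ref{lemma: star}.

\begin{proposition}\label{prop: key}
If $\pi$ has an upper obstruction of rank $i$ and weight $h'$, then $p_\pi(h')\le i$.
\end{proposition}

The second is the analogue of (C1).

\begin{proposition}\label{prop: exclusion}
Suppose that $\pi$ has an upper obstruction of rank $i$ and weight $h'$. If $\pi$ occurs for a space $V$ of signature $(p,q)$ with $h_V\ge h'+\kappa$, then $q+i\ge w$.
\end{proposition}

\begin{proof}
Let $X$ and $\Phi$ be as in the definition. Let $\mL$ be the space of invariants of the compact group $\Or(i)$ or $\Un(i)$ in $\mP^\square_{i,0}$. It is a $(\fG,\bK)$-module and a direct summand of $\mP^\square_{i,0}$. By the fundamental theorems of invariant theory, $u\mapsto u\cdot1$ identifies $\mL$ with the quotient of $S(\fP^+)$ by the ideal of $(i+1)$-minors.

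Put $\fQ=\fK\oplus\fP^+$ and $l=h'-\frac{i}{2}$. Let $\CC_l$ be the $(\fQ,\bK)$-module of weight $(l,\dots,l)$ on which $\fP^+$ acts trivially. By condition (2), there is a $(\fQ,\bK)$-map
$$\mL\otimes\CC_l\longrightarrow X,\qquad(u\cdot1)\otimes1\longmapsto u\Phi\quad(u\in S(\fP^+)).$$
Set $\Lambda=\mU(\fG)\otimes_{\mU(\fQ)}\CC_l$. By the tensor identity, the map extends to a surjection
$$\mL\otimes\Lambda\cong\mU(\fG)\otimes_{\mU(\fQ)}(\mL\otimes\CC_l)\longrightarrow X.$$
Hence there is a non-zero $G\times G$-map $(\mP_{i,0}\boxtimes\mP_{0,i})\otimes\Lambda\to\pi\boxtimes\pi^\vee$. Restricting to the second factor, we obtain a non-zero $G$-map
$$\mP_{0,i}\otimes\Lambda\longrightarrow\pi^\vee.$$
Combine it with a surjection $\mP_{p,q}\to\pi$. The result is a non-zero invariant pairing between $\mP_{p,q+i}$ and $\Lambda$. Let $M\neq0$ be the image of $\mP_{p,q+i}$ in the dual of $\Lambda$.

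All coordinates of the $\bK$-weights of $\Lambda\cong S(\fP^-)\otimes\CC_l$ are at most $l$. Signs are reversed once by restricting to the second factor and once by dualizing. So all coordinates of the weights of $M$ are at most $l$.

The signature $(p,q+i)$ has $h''=h_V-\frac{i}{2}\ge l+\kappa$. Therefore $\nu_{h''}^-(\sigma)=w$ for every $K$-type $\sigma$ of $M$. Proposition \ref{prop: inequality}, applied to a $K$-type of minimal degree, gives $q+i-w\ge0$.
\end{proof}

\subsection{Construction of obstructions}

\begin{lemma}\label{lemma: sum}
If $\alpha\ge0$, then $I_V$ is the sum of the modules $R(p',q')$ with $p'+q'=p+q$ and $p'\equiv p\bmod\kappa$.
\end{lemma}

\begin{proof}
This is well known, and follows from (D2) as follows. Put $m=p+q$, and let $\mu$ be a type of $I_V$. Let $p'$ be the least integer congruent to $p$ modulo $\kappa$ such that at most $p'$ entries of $\mu$ exceed $h'=p'-\frac{m}{2}$. By minimality, at least $p'-\kappa+1$ entries exceed $h'-\kappa$, and these entries are at least $h'$. So the number of entries less than $h'$ is at most $w-p'+\kappa-1\le m-p'$. Thus $\mu$ occurs in $R(p',m-p')$.
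\end{proof}

\begin{proposition}\label{prop: dichotomy}
Suppose that $\alpha\ge0$, and that some non-zero $T\in\Hom_{G\times G}(I_V,\pi\boxtimes\pi^\vee)$ vanishes on $R(V)$. Then, for some integer $k\ge1$, the representation $\pi$ has one of the following:
\begin{enumerate}
\item[(1)] an upper obstruction of rank $w-1-q-(k-1)\kappa$ and weight $h_V-k\kappa$;
\item[(2)] a lower obstruction of rank $w-1-p-(k-1)\kappa$ and weight $h_V+k\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $R_k=R(p-k\kappa,q+k\kappa)$. By Lemma \ref{lemma: sum}, $T$ is non-zero on some $R_k$. Choose such a $k$ with $|k|$ minimal. By symmetry, we may assume that $k\ge1$. Then $T$ induces a non-zero map on
$$X=(R_k+R_{k-1})/R_{k-1}.$$
This module is generated by the image of $\Phi_{h'}$, where $h'=h_V-k\kappa$.

Put $q''=q+(k-1)\kappa$. If $q''\ge w$, then $\Phi_{h'}\in R_{k-1}$ by (D2), and $X=0$. Hence $i=w-1-q''\ge0$. The $(i+1)$-minors of $\fP^+$ span an irreducible $\bK$-module, and they carry $\Phi_{h'}$ into the type
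$$(\underbrace{h'+\kappa,\dots,h'+\kappa}_{i+1},\underbrace{h',\dots,h'}_{q''}).$$
By (D2), this type lies in $R_{k-1}$. So $X$ is an upper obstruction of rank $i$ and weight $h'$.
\end{proof}

\subsection{Non-vanishing of zeta integrals}

\begin{theorem}\label{thm: zeta}
Suppose that $\alpha\ge0$. Let $T$ be any non-zero element of $\Hom_{G\times G}(I_V,\pi\boxtimes\pi^\vee)$, for instance $Z^*$. Then $\pi$ occurs for $V$ if and only if $T$ is non-zero on $R(V)$.
\end{theorem}

\begin{proof}
We have already noted that the condition is sufficient. Suppose that $\pi$ occurs for $V$ and that $T$ vanishes on $R(V)$. By Proposition \ref{prop: dichotomy} and symmetry, we may assume that $\pi$ has an upper obstruction of rank $i\le w-1-q$ and weight $h'\le h_V-\kappa$. This contradicts Proposition \ref{prop: exclusion}.
\end{proof}

\section{First occurrence}\label{sec: first occurrence}

We can now prove the main local theorem, in both cases (S) and (U).

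\begin{theorem}\label{thm: first occurrence}
An irreducible representation $\pi$ occurs for $V$ if and only if $p\ge p_\pi(h_V)$ and $q\ge q_\pi(h_V)$. Equivalently,
$$m_\pi(h)=w+d_\pi(h)-\min\big(d_\pi(h+\kappa)+2h,\;d_\pi(h-\kappa)-2h\big).$$
\end{theorem}

\begin{proof}
Fix $h$, and let $(p,q)$ be the signature of the first occurrence in this tower. By Corollary \ref{coro: necessity}, it suffices to show that $p=p_\pi(h)$ or $q=q_\pi(h)$. This is clear if $pq=0$, so we assume that $p,q\ge1$.

Suppose first that $p+q\le w+\kappa$. Take $h_1\equiv h\bmod\kappa$ as in (C2). If $h\notin\{h_1,h_1+\kappa\}$, we add the inequalities (C1) for $(h,h_1)$ and $(h,h_1+\kappa)$, and find $m_\pi(h)\ge w+2\kappa$. This is impossible. By symmetry, we may thus assume that $h=h_1+\kappa$.

Let $(p',q')$ be the first occurrence in the tower $h-\kappa$. Since $p+q=2q+2h$ and $p'+q'=2p'-2(h-\kappa)$, the equality (C2) reads $q+p'=w$. Corollary \ref{coro: necessity} gives $q\ge q_\pi(h)$ and $p'\ge p_\pi(h-\kappa)$. By (\ref{eq: complementary}), both are equalities.

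Suppose now that $p+q\ge w+\kappa+1$. The space $V_1$ of signature $(p-1,q-1)$ has $\alpha_{V_1}\ge0$, and $Z^*$ vanishes on $R(V_1)$. By Proposition \ref{prop: dichotomy} and symmetry, we may assume that $\pi$ has an upper obstruction of rank
$$i=w-q-(k-1)\kappa$$
and weight $h-k\kappa$, for some $k\ge1$. As $\pi$ occurs for $(p,q)$, Proposition \ref{prop: exclusion} forces $k=1$. Proposition \ref{prop: key} then gives $p_\pi(h-\kappa)\le w-q$. By (\ref{eq: complementary}), this says that $q_\pi(h)\ge q$. Hence $q=q_\pi(h)$.
\end{proof}

\begin{remark}
As an illustration, the even Weil representation of $\Mp(2n,\RR)$ has $K$-types $(\frac12+2j,\frac12,\dots,\frac12)$ with $j\ge0$. So $d_\pi(\frac12)=0$, $d_\pi(\frac52)=2n-2$ and $d_\pi(-\frac32)=2n$. The theorem gives the expected first occurrence $(1,0)$ in the tower $h=\frac12$.
\end{remark}

\section{Consequences of the first occurrence formula}\label{sec: consequences}

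In this section we evaluate the criterion for large $\alpha$ and for tempered representations.

\subsection{Large $\alpha$}

Choose a good filtration of $\pi$, so that $\gr\pi$ is a finitely generated $S(\fp)$-module. Its support is the associated variety of $\pi$. Let $r_\pm=r_\pm(\pi)$ be the largest $r$ such that the $r\times r$ minors of $\fp^\pm$ do not all vanish on this variety.

\begin{lemma}\label{lemma: slope}
As $h\to+\infty$, we have $d_\pi(h)=\frac{w-2r_+}{\kappa}h+O(1)$.
\end{lemma}

\begin{proof}
Write $r=r_+$, and let $J\subset S(\fp^+)$ be the ideal of $(r+1)$-minors. A power of $J$ kills $\gr\pi$. So every $K$-type $\sigma$ of $\pi$ occurs in $(S(\fp^+)/J)\otimes S(\fp^-)\otimes F$, for a fixed finite-dimensional $K$-module $F$. The highest weights of $S(\fp^+)/J$ have at most $2r/\kappa$ non-zero coordinates, and the weights of $S(\fp^-)$ are non-positive. Hence at least $n-2r/\kappa$ coordinates of $\sigma$ are bounded above by a constant. This gives the lower bound.

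Let $\Delta\in S(\fp^+)$ be the highest weight vector among the $r$-minors. Its weight has $2r/\kappa$ coordinates equal to $\kappa$, and the rest are zero. The minimal primes of the support of $\gr\pi$ are $K$-stable, and one of them, say $\fq$, does not contain $\Delta$. The vectors killed by $\fq$ form a $K$-stable $S(\fp)/\fq$-module, whose torsion submodule is proper and $K$-stable. So some highest weight vector $v$ has annihilator exactly $\fq$. Then $\Delta^jv$ is a non-zero highest weight vector for every $j\ge0$. Taking $j=\lfloor h/\kappa\rfloor$ gives the upper bound.
\end{proof}

\begin{theorem}\label{thm: large alpha}
Let $\pi$ be irreducible.
\begin{enumerate}
\item[(1)] If $\alpha\ge0$, $p\ge w-r_-(\pi)$ and $q\ge w-r_+(\pi)$, then $\pi$ occurs for $V$.
\item[(2)] If $\alpha$ is sufficiently large, depending on $\pi$, these inequalities are also necessary.
\end{enumerate}
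\end{theorem}

Part (1) should be compared with the sufficient condition of \cite{Zhu19}, which is stated in terms of generalized Whittaker models.

\begin{proof}
For $h\gg0$, Theorem \ref{thm: first occurrence} shows that the first occurrence in the tower $h$ has negative index $q_\pi(h)$. Recall also that
\begin{equation}\label{eq: increment}
d_\pi(h)-d_\pi(h-\kappa)=2q_\pi(h)-w.
\end{equation}

Suppose that (1) fails. By Proposition \ref{prop: dichotomy} and symmetry, we may assume that $\pi$ has an upper obstruction of rank $i\le w-1-q<r_+$. Proposition \ref{prop: exclusion} gives $q_\pi(h)\ge w-i$ for all $h\gg0$. Then (\ref{eq: increment}) contradicts Lemma \ref{lemma: slope}.

By (1), the integers $w-r_+-q_\pi(h)$ are non-negative for $h\gg0$. By (\ref{eq: increment}) and Lemma \ref{lemma: slope}, their partial sums are bounded. Hence they vanish for $h\gg0$. If $q<w-r_+$ and $\alpha$ is large, then $h_V$ is large, so $q<q_\pi(h_V)$ and $\pi$ does not occur. The condition on $p$ follows by symmetry.
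\end{proof}

\subsection{Tempered representations}

In this subsection we are in case (S). For tempered representations in case (U), see \cite{Ato20}.

\begin{proposition}\label{prop: induction}
Let $\tau$ be an irreducible representation of the cover of $\GL(k,\RR)$, and suppose that $\pi=\tau\rtimes\pi_0$ is irreducible. Then $\pi$ occurs for $(p,q)$ if and only if $p,q\ge k$ and $\pi_0$ occurs for $(p-k,q-k)$.
\end{proposition}

\begin{proof}
The number $d_\pi(h)$ is the least $e$ with $\Hom_K(\chi_h\otimes W_\CC^{\otimes e},\pi)\neq0$. Apply Frobenius reciprocity to the cover of $\Or(k)\times\Un(n-k)$. We get $d_\pi(h)=d_\tau(h)+d_{\pi_0}(h)$, where $d_\tau(h)$ is the least degree of an $\Or(k)$-type of $\tau\otimes\chi_h^{-1}$. Since $d_\tau(h)$ depends only on $h$ modulo $2$, we have $p_\pi=p_{\pi_0}+k$ and $q_\pi=q_{\pi_0}+k$.
\end{proof}

Every irreducible tempered representation is irreducibly induced in this way from a limit of discrete series $\pi_0$ \cite{KZ82,AB98}. We count the discrete series among the limits.

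A limit of discrete series is given by numbers $\lambda_1\ge\dots\ge\lambda_n\ge0$ in $h+\ZZ$ and signs $\epsilon_j$, with $\epsilon_j\neq\epsilon_{j+1}$ whenever $\lambda_j=\lambda_{j+1}$. Its parameter is $(\epsilon_j\lambda_j)_j$, and its positive system $\Psi$ consists of the roots $2\epsilon_ie_i$ and $\epsilon_ie_i\pm e_j$ for $i<j$. Put $E_j=\epsilon_1+\dots+\epsilon_j$ and $E_0=0$. From now on, highest weights are taken with respect to $\Psi$. The lowest $K$-type has highest weight $(\epsilon_j\lambda_j+E_j)_j$.

\begin{theorem}\label{thm: discrete}
Let $\pi$ be as above, suppose that $\alpha\ge0$, and put $k=\#\{j:\lambda_j>\frac{\alpha}{2}\}$. Then $\pi$ occurs for $V$ if and only if
\begin{equation}\label{eq: ballot}
n-q\le E_j\le p-n
\end{equation}
for all $k\le j\le n$.
\end{theorem}

The proof uses a translation principle for occurrence.

\begin{lemma}\label{lemma: translation}
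Let $\pi_1$ be an irreducible quotient of $\pi\otimes W_\CC$. Suppose that $\pi$ and $\pi_1$ have infinitesimal characters $(z,\lambda_2,\dots,\lambda_n)$ and $(z+1,\lambda_2,\dots,\lambda_n)$, with $z\neq-\frac{\alpha+1}{2}$. If $\pi$ occurs for $V$, then so does $\pi_1$.
\end{lemma}

\begin{proof}
Let $a(v,u)$ be the Heisenberg operator on $\mP_V$ attached to $v\otimes u\in V_\CC\otimes W_\CC$, scaled so that $[a(v,u),a(v',u')]=(v,v')\langle u,u'\rangle$. Choose an orthonormal basis $v_j$ of $V_\CC$, and bases of $W_\CC$ with $\langle u^l,u_{l'}\rangle=\delta_{ll'}$. Define $G$-maps
$$\mP_V\otimes W_\CC\xrightarrow{\ D\ }\mP_V\otimes V_\CC\xrightarrow{\ D'\ }\mP_V\otimes W_\CC$$
by $D(f\otimes u)=\sum_ja(v_j,u)f\otimes v_j$ and $D'(f\otimes v)=\sum_la(v,u^l)f\otimes u_l$.

Let $C$ be the Casimir element, acting by $|\lambda|^2-|\rho|^2$ at infinitesimal character $\lambda$. On a tensor product, put $\Omega=\frac12(C-C\otimes1-1\otimes C)$. Symmetrizing the products of Heisenberg operators gives $D'D=c\,\Omega+\frac{p+q}{2}$, with $c$ independent of $V$. Here we use that $\fg$ occurs once in $\End(W_\CC)$. If $V$ is positive definite and $u$ has weight $-e_1$, then $D(1\otimes u)=0$ and $\Omega(1\otimes u)=-\frac{p}{2}(1\otimes u)$. Hence $c=1$.

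Let $\varphi$ be the surjection $\mP_V\otimes W_\CC\to\pi\otimes W_\CC\to\pi_1$. Comparing infinitesimal characters, we find $\varphi\,\Omega=(z-n)\varphi$. So $\varphi D'D=(z+\frac{\alpha+1}{2})\varphi\neq0$. Thus $\varphi D'$ is a non-zero map to $\pi_1$ from a sum of copies of $\mP_V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: discrete}]
We use induction on $n$, the case $n=0$ being trivial. Write $\epsilon=\epsilon_1$. Let $\pi'$ be the limit of discrete series obtained by deleting $(\lambda_1,\epsilon_1)$, and let $V'$ have signature $(p-1-\epsilon,q-1+\epsilon)$. The value of $\alpha$ is unchanged. If an entry of this signature is negative, we agree that $\pi'$ does not occur for $V'$.

\emph{Step 1: if $\pi$ occurs for $V$, then $\pi'$ occurs for $V'$, and the converse holds if $k\ge1$.} For $t\in\lambda_1+\ZZ_{\ge0}$, let $\pi_t$ be obtained by replacing $\lambda_1$ with $t$. By the translation principle \cite[Chapter VII]{KnV95}, $\pi_t$ is a direct summand of $\pi_{t+1}\otimes W_\CC$. By adjunction, $\pi_{t+1}$ is a quotient of $\pi_t\otimes W_\CC$. Lemma \ref{lemma: translation} with $z=t$ shows that occurrence passes from $\pi_t$ to $\pi_{t+1}$. With $z=-t-1$, it gives the converse for $t>\frac{\alpha}{2}$. It remains to show that, for $t\gg0$, $\pi_t$ occurs for $V$ exactly when $\pi'$ occurs for $V'$.

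The representation $\pi_t$ is cohomologically induced from the cover of $\Un(1)\times\Sp(2n-2,\RR)$. By the generalized Blattner formula \cite[Chapter V]{KnV95}, the highest weight $\sigma$ of each of its $K$-types is the sum of
\begin{equation}\label{eq: bottom}
(\epsilon(t+1),\sigma'_1+\epsilon,\dots,\sigma'_{n-1}+\epsilon),\qquad\sigma'\text{ a $K$-type of }\pi',
\end{equation}
and some roots $\epsilon(e_1+e_j)$. Adding such a root does not decrease $\epsilon(\sigma_1-h)+\sum_{j>1}|\sigma_j-h|$. Conversely, for fixed $\sigma'$ and $t\gg0$, the weight (\ref{eq: bottom}) is dominant and occurs in the bottom layer. So for fixed $h$ and $t\gg0$,
$$d_{\pi_t}(h)=t+1-\epsilon h+d_{\pi'}(h-\epsilon).$$
Hence $p_{\pi_t}(h)=p_{\pi'}(h-\epsilon)+1+\epsilon$ and $q_{\pi_t}(h)=q_{\pi'}(h-\epsilon)+1-\epsilon$. Step 1 now follows from Theorem \ref{thm: first occurrence}.

The conditions of the theorem for $(\pi',V')$ are the inequalities (\ref{eq: ballot}) with $j\ge\max(k,1)$. This proves the theorem if $k\ge1$. From now on $k=0$.

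\emph{Step 2: necessity.} By Step 1, only $j=0$ remains. By symmetry, assume that $\epsilon=1$. Then $p\ge n+1$ by the case $j=1$. Suppose that $q<n$. By (H1), a $K$-type of $\mP_V$ has at most $q$ coordinates less than $h_V$. So the largest coordinate $\lambda_1+1$ of the lowest $K$-type is at least $h_V$. This gives $\lambda_1\ge h_V+q-n=\frac{\alpha+1}{2}$, contrary to $k=0$.

\emph{Step 3: sufficiency.} By Theorem \ref{thm: large alpha}(1) and symmetry, it suffices to show that $r_+(\pi)\ge n+\min_jE_j$. The associated variety of $\pi$ contains every linear form on $\fp$ supported on the non-compact roots of $\Psi$. This is \cite{BB85} for discrete series, and follows for limits by translation.

On $\fp^+$, these forms are the symmetric matrices whose $(i,j)$ entry, for $i\le j$, is arbitrary if $\epsilon_i=1$ and zero otherwise. Reading the signs from left to right, match each minus sign with an earlier unmatched plus sign whenever possible. Exactly $-\min_jE_j$ minus signs remain unmatched. Put $1$ in the entries of the matched pairs and in the diagonal entries of the unmatched plus signs. The resulting matrix has rank $n+\min_jE_j$.
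\end{proof}

\begin{remark}
By (C1), at most one tower in each class has its first occurrence at $\alpha\le0$, and the exact index for that tower is then given by (C2). So Proposition \ref{prop: induction} and Theorem \ref{thm: discrete} determine all first occurrences of all tempered representations in case (S).
\end{remark}

\section{Global theta lifts}\label{sec: global}

Let $F$ be a number field. Let $W$ be symplectic and $V$ quadratic over $F$, or let $W$ be skew-Hermitian and $V$ Hermitian over a quadratic extension of $F$. We fix an additive character and splitting characters, and denote the splitting character attached to $V$ by $\chi_V$. As before, $\alpha$ is $\dim V-\dim W-1$ in the first case and $\dim V-\dim W$ in the second.

Let $\pi$ be an irreducible cuspidal representation of the isometry group of $W$. When $V$ is quadratic of odd dimension, we take a genuine one of the metaplectic group. Let $\Theta_V(\pi)$ be its global theta lift, and let $L(s,\pi\times\chi_V)$ be the complete standard $L$-function of the doubling method.

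Assume that $\alpha>0$ and that $\Theta_{V'}(\pi)=0$ for all smaller $V'$ in the Witt tower of $V$. We use the following results of \cite[Theorem 1.3 and \S 11]{GQT14} and \cite{Yam14}. In the range of absolute convergence, the inner product formula goes back to \cite{Li92}.

\begin{enumerate}
\item[(G1)] If $\Theta_V(\pi)\neq0$, then all local lifts are non-zero. If all local lifts are non-zero, then $L(s,\pi\times\chi_V)$ is holomorphic at $\frac{\alpha+1}{2}$, and the inner product of two lifts with factorizable data is a non-zero constant times
$$L\big(\tfrac{\alpha+1}{2},\pi\times\chi_V\big)\prod_vZ_v^*.$$
Here $Z_v^*$ is evaluated on the corresponding section in $R(V_v)$ and the corresponding matrix coefficient, and almost all factors equal $1$.
\item[(G2)] Suppose that $v$ is not a real place of type (S) or (U). Then $Z_v^*$ is non-zero on $R(V_v)$ if and only if $\theta_{V_v}(\pi_v)\neq0$.
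\end{enumerate}

\begin{theorem}\label{thm: global}
Under these assumptions, $\Theta_V(\pi)\neq0$ if and only if:
\begin{enumerate}
\item[(1)] $\theta_{V_v}(\pi_v)\neq0$ for every place $v$;
\item[(2)] $L(\frac{\alpha+1}{2},\pi\times\chi_V)\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Both conditions are necessary by (G1). Suppose that they hold. Then $Z_v^*$ is non-zero on $R(V_v)$ for every $v$, by Theorem \ref{thm: zeta} at the real places of type (S) or (U) and by (G2) at the other places. So some inner product in (G1) is non-zero.
\end{proof}

At the real places of type (S) or (U), condition (1) is decided by Theorem \ref{thm: first occurrence}. Condition (2) can often be read from the Arthur parameter. For symplectic $W$, the representation $\pi$ has a parameter $\psi=\boxplus_i\tau_i\boxtimes r(b_i)$ by \cite{Art13,GI18}. The $\tau_i$ are unitary cuspidal representations of general linear groups, and $r(b)$ is the $b$-dimensional irreducible representation of $\mathrm{SL}(2,\CC)$. The hypotheses on which Arthur's classification rests are discussed in the introduction of \cite{Li24}.

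\begin{corollary}\label{coro: hasse}
Let $W$ be symplectic, let $\pi$ be cuspidal with parameter $\psi$, and let $V$ be any quadratic space with $\alpha\ge\max_ib_i$. Then $\Theta_V(\pi)\neq0$ if and only if $\theta_{V_v}(\pi_v)\neq0$ for every $v$.
\end{corollary}

\begin{proof}
Suppose that all local lifts are non-zero. If $\pi$ has a non-zero lift to a smaller member of the tower, then $\Theta_V(\pi)\neq0$ by the tower property \cite{Ral84}. Otherwise Theorem \ref{thm: global} applies. Outside a finite set $S$ of places,
$$L^S(s,\pi\times\chi_V)=\prod_i\prod_{j=0}^{b_i-1}L^S\big(s-\tfrac{b_i-1}{2}+j,\tau_i\otimes\chi_V\big).$$
At $s=\frac{\alpha+1}{2}$, every argument on the right is at least $1$, so no factor vanishes \cite{JS76}. Local $L$-factors have no zeros. Hence condition (2) holds.
\end{proof}

\section{Proof of Proposition \ref{prop: key}}\label{sec: proof}

Let $X$ be an upper obstruction for $\pi$ of rank $i$ and weight $h$, with generator $\Phi$. Fix a non-zero $G\times G$-map $T:X\to\pi\boxtimes\pi^\vee$. It is surjective. We have to show that
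\begin{equation}\label{eq: goal}
d_\pi(h)\le d_\pi(h+\kappa)-w+2i.
\end{equation}

Filter $X$ by $X_e=\mU_e(\fG)\Phi$. Then $\gr X$ is a cyclic module over $S(\fP^+\oplus\fP^-)$. We compare it with the Fock model of an auxiliary space $V_0$ of signature $(i,N)$, where $N\ge w$ is arbitrary. Only symbols will be used. We may therefore twist the action of $\bK$ on $\mP^\square_{V_0}$ so that the vacuum has weight $(h,\dots,h)$. With this twist, Lemma \ref{lemma: star} holds for $\mP_{V_0}$ with the present $h$ and with $p=i$.

\subsection{The graded module}

\begin{lemma}\label{lemma: graded}
There is a surjection, compatible with $\bK$ and $S(\fP^+\oplus\fP^-)$,
$$\big(\mP^\square_{V_0}/\fp_{V_0}\cdot\mP^\square_{V_0}\big)^{K_{V_0}}\longrightarrow\gr X.$$
\end{lemma}

\begin{proof}
The ring $\mB=(\mP_{V_0}^\square)^{K_{V_0}}$ is generated by the entries of $A=x\,{}^tx'$ and $B=y\,{}^ty'$, which are the symbols of $\fP^+$ and $\fP^-$. Since $N\ge w$, the second fundamental theorem shows that $\mB$ is the quotient of $S(\fP^+\oplus\fP^-)$ by the $(i+1)$-minors of $\fP^+$. These minors kill $\Phi$, so $\mB$ surjects onto $\gr X$.

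Taking invariants is exact. It therefore remains to show that the ideal $\mJ=(\fp_{V_0}\cdot\mP^\square_{V_0})^{K_{V_0}}$ maps to zero. By the first fundamental theorem, the covariants of type $\fp_{V_0}^*$ are generated over $\mB$ by the tensor products of a row of $x'$ with a row of $y'$, and of a row of $x$ with a row of $y$. Hence $\mJ$ is generated by the entries of
$$x'({}^txy)\,{}^ty'={}^tA\,B\qquad\text{and}\qquad x({}^tx'y')\,{}^ty=A\,{}^tB.$$
The entries of each product span a quotient of $\CC\Phi\otimes\End(\CC^w)$, where $\CC^w$ is the standard representation of one unitary factor of $\bK$. By (D1), the type $\CC\Phi\otimes\mathfrak{sl}_w$ does not occur in $X$, and the type of $\Phi$ occurs only in $X_0$. So these entries vanish in $X_2/X_1$.
\end{proof}

Let $\fp_2\subset\fP^+\oplus\fP^-$ be the copy of $\fp$ belonging to the second factor of $G\times G$.

\begin{lemma}\label{lemma: types}
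If the $K\times K$-type $\sigma_1\boxtimes\sigma_2^\vee$ occurs in $\gr X/\fp_2\gr X$, then
$$\deg_h\sigma_2\le\deg_h\sigma_1+2\big(i-\nu_h^+(\sigma_1)\big).$$
\end{lemma}

\begin{proof}
Write $\mP_{V_0}^\square=\mP_1\otimes\mP_2$ according to the two factors. Let $\mH_1\subset\mP_1$ be the $K$-harmonics and $\mH'_2\subset\mP_2$ the $K_{V_0}$-harmonics.

The symbol of an element of $\fp_{V_0}$ is the sum of its symbols in $\mP_1$ and in $\mP_2$. So, modulo $\fp_{V_0}\cdot\mP^\square_{V_0}$, such a symbol can be moved from the first factor to the second. By (\ref{eq: harmonics}), $\mH_1\otimes\mP_2$ surjects onto the quotient. Dividing also by $\fp_2$, we may replace $\mP_2$ with $\mH'_2$. By Lemma \ref{lemma: graded}, $\gr X/\fp_2\gr X$ is thus a $K\times K$-quotient of
$$(\mH_1\otimes\mH'_2)^{K_{V_0}}.$$

Hence there is a $K_{V_0}$-type $\tau$ in $(\mH_1)_{\sigma_1}$ such that $\sigma_2^\vee$ occurs in $(\mH'_2)_{\tau^\vee}$. By (H2), the latter space is homogeneous of degree $\deg\tau$, so $\deg_h\sigma_2\le\deg\tau$. We conclude by Lemma \ref{lemma: star}.
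\end{proof}

\subsection{End of the proof}

Choose a $K$-type $\sigma_1$ of $\pi$ with $\deg_{h+\kappa}\sigma_1=d_\pi(h+\kappa)$. Let $Y_e$ be the $\sigma_1$-isotypic part of $X_e$ for the first copy of $K$, and put $Y_{-1}=0$. Since $T$ is surjective, there is a least $e$ with $T(Y_e)\neq0$.

The map $T$ kills $Y_{e-1}$, and by equivariance it kills $\fp_2Y_{e-1}$. So it induces a non-zero $K\times K$-map
$$Y_e/(Y_{e-1}+\fp_2Y_{e-1})\longrightarrow\pi\boxtimes\pi^\vee.$$
The source is the $\sigma_1$-isotypic part of $\gr X/\fp_2\gr X$ in degree $e$. It therefore contains $\sigma_1\boxtimes\sigma_2^\vee$ for some $K$-type $\sigma_2$ of $\pi$. By Lemma \ref{lemma: types} and (\ref{eq: shift}),
$$d_\pi(h)\le\deg_h\sigma_2\le\deg_h\sigma_1-2\nu_h^+(\sigma_1)+2i=d_\pi(h+\kappa)-w+2i.$$
This is (\ref{eq: goal}), and Proposition \ref{prop: key} is proved.\qed

\begin{thebibliography}{KnV95}

\bibitem[Ada89]{Ada89} J. Adams, \emph{$L$-functoriality for dual pairs}, Ast\'erisque 171--172 (1989).

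\bibitem[AB95]{AB95} J. Adams and D. Barbasch, \emph{Reductive dual pair correspondence for complex groups}, J. Funct. Anal. 132 (1995).

\bibitem[AB98]{AB98} J. Adams and D. Barbasch, \emph{Genuine representations of the metaplectic group}, Compositio Math. 113 (1998).

\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.

\bibitem[Ato20]{Ato20} H. Atobe, \emph{On the non-vanishing of theta liftings of tempered representations of $\Un(p,q)$}, Adv. Math. 363 (2020).

\bibitem[AG17]{AG17} H. Atobe and W. T. Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. 210 (2017).

\bibitem[BH21]{BH21} P. Baki\'c and M. Hanzer, \emph{Theta correspondence for $p$-adic dual pairs of type I}, J. Reine Angew. Math. 774 (2021).

\bibitem[BS17]{BS17} Y. Bao and B. Sun, \emph{Coincidence of algebraic and smooth theta correspondences}, Represent. Theory 21 (2017).

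\bibitem[BB85]{BB85} W. Borho and J.-L. Brylinski, \emph{Differential operators on homogeneous spaces III}, Invent. Math. 80 (1985).

\bibitem[Che26]{Che26} J. Chen, \emph{Construction of local Arthur packets for metaplectic groups and the Adams conjecture}, arXiv:2603.11602.

\bibitem[GI18]{GI18} W. T. Gan and A. Ichino, \emph{The Shimura--Waldspurger correspondence for $\Mp_{2n}$}, Ann. of Math. 188 (2018).

\bibitem[GQT14]{GQT14} W. T. Gan, Y. Qiu and S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).

\bibitem[How89]{How89} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).

\bibitem[JS76]{JS76} H. Jacquet and J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).

\bibitem[KV78]{KV78} M. Kashiwara and M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).

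\bibitem[KnV95]{KnV95} A. Knapp and D. Vogan, \emph{Cohomological induction and unitary representations}, Princeton Univ. Press, 1995.

\bibitem[KZ82]{KZ82} A. Knapp and G. Zuckerman, \emph{Classification of irreducible tempered representations of semisimple groups}, Ann. of Math. 116 (1982).

\bibitem[KR90]{KR90} S. Kudla and S. Rallis, \emph{Degenerate principal series and invariant distributions}, Israel J. Math. 69 (1990).

\bibitem[KR05]{KR05} S. Kudla and S. Rallis, \emph{On first occurrence in the local theta correspondence}, in: Automorphic representations, $L$-functions and applications: progress and prospects, de Gruyter, 2005.

\bibitem[LZ97]{LZ97} S. T. Lee and C.-B. Zhu, \emph{Degenerate principal series and local theta correspondence II}, Israel J. Math. 100 (1997).

\bibitem[LZ98]{LZ98} S. T. Lee and C.-B. Zhu, \emph{Degenerate principal series and local theta correspondence}, Trans. Amer. Math. Soc. 350 (1998).

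\bibitem[Li89]{Li89} J.-S. Li, \emph{Singular unitary representations of classical groups}, Invent. Math. 97 (1989).

\bibitem[Li90]{Li90} J.-S. Li, \emph{Theta lifting for unitary representations with nonzero cohomology}, Duke Math. J. 61 (1990).

\bibitem[Li92]{Li92} J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).

\bibitem[Li24]{Li24} W.-W. Li, \emph{Arthur packets for metaplectic groups}, arXiv:2410.13606.

\bibitem[LM15]{LM15} H. Y. Loke and J.-J. Ma, \emph{Invariants and $K$-spectrums of local theta lifts}, Compos. Math. 151 (2015).

\bibitem[M\oe89]{Moe89} C. M\oe glin, \emph{Correspondance de Howe pour les paires r\'eductives duales: quelques calculs dans le cas archim\'edien}, J. Funct. Anal. 85 (1989).

\bibitem[Pau98]{Pau98} A. Paul, \emph{Howe correspondence for real unitary groups}, J. Funct. Anal. 159 (1998).

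\bibitem[Pau05]{Pau05} A. Paul, \emph{On the Howe correspondence for symplectic-orthogonal groups}, J. Funct. Anal. 228 (2005).

\bibitem[Ral84]{Ral84} S. Rallis, \emph{On the Howe duality conjecture}, Compositio Math. 51 (1984).

\bibitem[SZ15]{SZ15} B. Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Yam14]{Yam14} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).

\bibitem[Zhu19]{Zhu19} C.-B. Zhu, \emph{Vanishing and nonvanishing in local theta correspondence}, in: Representations of reductive groups, Proc. Sympos. Pure Math. 101, 2019.

\end{thebibliography}

\end{document}
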